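\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Spd}{\mathrm{Spd}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\sM}{\mathscr{M}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
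\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title{An implicit function theorem for diamonds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the moduli space of sections of a smooth space over the Fargues--Fontaine curve is a perfectoid ball near any section whose tangent bundle has slopes in $(0,1]$. Near such a section it is therefore isomorphic, as a diamond, to its Banach--Colmez tangent space. The result holds in families, applies to intersections of rigid analytic varieties with Banach--Colmez spaces, and gives a geometric form of the Jacobian criterion of Fargues and Scholze. We deduce that an infinite level local Shimura variety with fixed determinant is a perfectoid ball near every classical point that is not very special, and we prove Howe's cohomological smoothness conjecture for all moduli of local shtukas with one leg.
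\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an algebraically closed non-archimedean field $C$ over $\Qp$. Let $X$ be the adic Fargues--Fontaine curve of $C^\flat$, and let $\infty\in X$ be the point attached to $C$. For a smooth separated morphism $Z\to X$, write $\cM_Z$ for the functor sending a perfectoid space $T/C^\flat$ to the set of sections $X_T\to Z$. If $Z$ is the total space of a vector bundle $\cE$, this is the Banach--Colmez space $\BC(\cE)$, which we always regard as a diamond. In general a section $x$ determines a vector bundle $\cT_x:=x^*T_{Z/X}$, and $\BC(\cT_x)$ serves as the tangent space of $\cM_Z$ at $x$. It is natural to ask whether $\cM_Z$ is isomorphic to this tangent space near $x$.

Two weaker statements are known. For quasi-projective $Z$, Fargues and Scholze proved that $\cM_Z$ is cohomologically smooth where $\cT_x$ has positive slopes \cite[Theorem IV.4.2]{FS}; see \cite{SchMot} for a motivic version. Lacking a direct comparison with $\BC(\cT_x)$, they argue by deformation to the normal cone. Howe and Li \cite{HL} obtained a direct comparison on $C$-points, for transverse intersections of complementary dimension and for the Lubin--Tate tower. Their charts depend on splittings of $\Qp$-Banach spaces, and these splittings are not morphisms of diamonds. Our main result compares the diamonds themselves. We write $\bB^d_S$ for the closed perfectoid unit ball of dimension $d$ over $S$, with coordinates $y_1^{1/p^\infty},\dots,y_d^{1/p^\infty}$.

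\begin{maintheorem}\label{thm.A}
Let $x$ be a section of $Z\to X$ such that $\cT_x$ has degree $d$ and Harder--Narasimhan slopes in $(0,1]$. Then $x$ has an open neighborhood in $\cM_Z$ that is isomorphic to $\bB^d_{C^\flat}$, and hence to an open neighborhood of $0$ in $\BC(\cT_x)$.

More generally, let $S$ be a perfectoid space over $\Fbar$, let $Z\to X_S$ be smooth and separated, and let $x$ be such a section over the completed algebraic closure $\bar s$ of a point of $S$. Then, for some \'etale neighborhood $S'$ of $\bar s$, an open neighborhood of $x$ in $\cM_Z\times_SS'$ is isomorphic over $S'$ to $\bB^d_{S'}$.
\end{maintheorem}

\begin{remark}
The hypothesis on the slopes says that $\BC(\cT_x)$ is the universal cover of a formal $p$-divisible group. If slope $0$ is allowed, then $\cM_Z$ need not be locally isomorphic to its tangent space (Remark \ref{rem.cm}). Our isomorphism depends on infinitely many choices, and we do not claim that it is differentiable in any sense.
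\end{remark}

The theorem applies to the intersections considered in \cite{HL}, now in positive dimension. For a subspace $W$ of the fiber $\infty^*\cE$, let $\cE_W\subseteq\cE$ be the bundle of sections whose value at $\infty$ lies in $W$.

\begin{maincorollary}\label{cor.B}
Let $\cE$ have slopes in $[0,1]$, let $M$ be a smooth locally closed rigid analytic subvariety of the affine space $\infty^*\cE$, and let $x$ be a $C$-point of $\BC(\cE)\times_{\infty^*\cE}M$. Let $W$ be the tangent space of $M$ at the image of $x$. If $\cE_W$ has positive slopes, then $x$ has an open neighborhood in this intersection that is a perfectoid ball of dimension $\deg\cE-\operatorname{codim}M$.
\end{maincorollary}

\begin{example}
The hypothesis means that the intersection is transverse at $x$ and that its tangent space is connected. If $\cE=\cO(2/3)$ and $M\subseteq\bA^3_C$ is a surface, then $\cE_W$ is either $\cO(1/3)$ or $\cO(1/2)\oplus\cO$. In the first case the intersection is a perfectoid disc near $x$.
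\end{example}

We also obtain a description at every point, classical or not, and for all positive slopes. Call $P\to\cM$ a \emph{ball submersion of dimension $e$} if, for every perfectoid space $T\to\cM$, the pullback $P\times_\cM T$ is a perfectoid space that is locally isomorphic over $T$ to an open subspace of $\bB^e_T$.

\begin{maintheorem}\label{thm.C}
Let $S$ be a perfectoid space over $\Fbar$ and let $Z\to X_S$ be smooth and separated. Let $x$ be any geometric point of $\cM_Z$ such that $\cT_x$ has positive slopes and degree $d$. Then $x$ lies in the image of a ball submersion $P\to\cM_Z$ of some dimension $e$ such that $P\to S$ is a ball submersion of dimension $d+e$. If $\cM_Z\to S$ is compactifiable and representable in locally spatial diamonds, then it is cohomologically smooth near $x$.
\end{maintheorem}

Thus the Jacobian criterion follows from the smoothness of the ball, and quasi-projectivity is needed only to ensure that $\cM_Z$ is a reasonable diamond.

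\begin{question}
Is the locus in $\cM_Z$ with slopes in $(0,1]$ locally \'etale over a perfectoid ball at its non-classical points too? We prove only the statement of Theorem \ref{thm.C} at these points.
\end{question}

\subsection{Local shtukas}
Let $G$ be a connected reductive group over a finite extension $E\subseteq C$ of $\Qp$, let $[\mu]$ be a conjugacy class of cocharacters, and let $b\in B(G,[\mu^{-1}])$. Let $\sM^\tau/\Spd\,C$ be the moduli space of local shtukas with one leg, infinite level, type $[\mu]$ and fixed determinant $\tau$, as in \cite{Howe}. A geometric point is \emph{very special} if its Hodge--Tate lattice period has a non-discrete stabilizer in $G^\der(E)$.

\begin{maintheorem}\label{thm.D}\leavevmode
\begin{enumerate}
\item The complement of the very special locus in $\sM^\tau$ is cohomologically smooth over $\Spd\,C$.
\item If $\mu$ is minuscule, then every $C$-point of $\sM^\tau$ that is not very special has an open neighborhood isomorphic to $\Spa\,C\langle y_1^{1/p^\infty},\dots,y_d^{1/p^\infty}\rangle$, where $d=\langle2\rho,\mu\rangle$.
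\end{enumerate}
\end{maintheorem}

Part (1) is \cite[Conjecture 1.1.4]{Howe}. It was known for Rapoport--Zink spaces of EL type, by Ivanov and Weinstein \cite{IW} for basic $b$ and by Howe \cite{Howe} for all $b$. For the Lubin--Tate tower, part (2) applies at every formal group without extra endomorphisms. The closest earlier results we know in this direction are Weinstein's semistable models in height two \cite{Wein} and the Banach manifold structure on $C$-points in \cite[\S5]{HL}.

\subsection{Proofs}
Near $x$, the space $\cM_Z$ is the zero set of a small Lipschitz perturbation of a linear surjection with kernel $K=\BC(\cT_x)$. At every point and every scale it is then very close to a translate of $K$. Newton's method produces maps from a ball in $K$ to $\cM_Z$ which are bijective up to any prescribed error. Fractional exponents can make these maps non-injective at finer scales, so one cannot simply pass to a limit. We alternate two operations instead. The first removes the fractional exponents visible at the current scale. The second changes the coordinates on the ball, by a substitution that is exactly invertible, to coordinates adapted to the next scale. The limit is an isomorphism.

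Correcting a parametrization one scale at a time is the strategy of Reifenberg's disc theorem \cite{Reif}, and our correction is a center of mass in the spirit of \cite{Karcher}. The description of $\cM_Z$ on an annulus and the use of Newton's method come from the proof of formal smoothness in \cite[\S IV.4]{FS}.

\subsection{Outline}
We collect preliminaries in \S\ref{s.prelim}. In \S\ref{s.lip} we prove the implicit function theorem for Lipschitz perturbations. In \S\ref{s.main} we deduce Theorem \ref{thm.A}, Corollary \ref{cor.B} and Theorem \ref{thm.C}. In \S\ref{s.sht} we prove Theorem \ref{thm.D}.

\section{Preliminaries}\label{s.prelim}

Fix an affinoid perfectoid space $S$ over $\Fbar$ and a pseudo-uniformizer $\varpi$ on $S$. A \emph{test object} is an affinoid perfectoid space $T=\Spa(A,A^+)$ over $S$. Let $v$ be the spectral valuation on $A$, normalized by $v(\varpi)=1$. On tuples and matrices, $v$ is the minimum over the entries. The symbol $O(s)$ denotes a quantity with $v\ge s$.

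\subsection{Banach spaces}
Given test objects $T_i=\Spa(A_i,A_i^+)$, $i\geq1$, the ring $\prod A_i^+$ defines a test object in which each $T_i$ is open and closed. We call it the \emph{amalgam} of the $T_i$.

\begin{lemma}\label{lem.unif}
Let $V$ and $W$ be contravariant functors from test objects to $\Qp$-Banach spaces with chosen norms. Suppose that pullbacks do not increase norms, and that finite disjoint unions go to products with the maximum norm. Let $L:V\to W$ be linear and surjective on every test object. Then there is a $\kappa\ge1$, independent of $T$, such that every $w\in W(T)$ has a preimage of norm at most $\kappa\|w\|$.
\end{lemma}
\begin{proof}
Otherwise, after scaling, there are $w_i\in W(T_i)$ with $\|w_i\|\to0$ such that every preimage of $w_i$ has norm at least $i$. The sum of their extensions by zero converges on the amalgam. A preimage of this sum restricts to preimages of the $w_i$ of bounded norm, a contradiction.
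\end{proof}

\subsection{Banach--Colmez spaces}\label{ss.bc}
We use the annuli $Y_{T,I}$ of \cite[\S II.1]{FS}, formed using $\varpi$. The curve $X_T$ is obtained from the affinoid $Y_{T,[1,p]}$ by gluing its open subsets $Y_{T,[1,1]}$ and $Y_{T,[p,p]}$ along Frobenius. The rings $\cO(Y_{T,I})$ depend only on $A$. We give them the spectral norm $\|\cdot\|$, with $\|p\|=1/p$.

Fix a direct sum $\cE_0$ of standard bundles $\cO(\lambda)$ with $0<\lambda\le1$, of rank $r$ and degree $d\ge1$. It is given by a gluing matrix $b_0\in\GL_r(\Qp)$. Put
\[
V(T)=\cO(Y_{T,[1,p]})^r,\qquad W(T)=\cO(Y_{T,[1,1]})^r,\qquad L(u)=u-b_0\varphi(u).
\]
The cokernel of $L$ is $H^1(X_T,\cE_0)$, which vanishes by \cite[Proposition II.2.5]{FS}. Let $\kappa$ be as in Lemma \ref{lem.unif}. The kernel of $L$ is $\BC(\cE_0)(T)$. By \cite[Theorem A]{SW13} (see also \cite[\S3.2]{IW}), $\BC(\cE_0)$ is the universal cover of a formal $p$-divisible group $\cG$ of dimension $d$ with the same slopes.

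We take $\cG$ to be a product of groups over $\Fp$, using $\widehat{\mathbb G}_m$ for slope $1$ and the group with Dieudonn\'e module $\mathbb Z_p[\mathsf F,\mathsf V]/(\mathsf F\mathsf V-p,\mathsf F^{h_0-d_0}-\mathsf V^{d_0})$ for slope $d_0/h_0<1$. On the latter, $[p^{d_0}]$ is the $h_0$-th power of Frobenius. Write $\oplus$ and $\ominus$ for the operations of $\cG$.

\begin{lemma}\label{lem.unip}
Each factor of slope less than $1$ has coordinates over $\Fp$ in which the Jacobian matrix of $\beta\mapsto\alpha\oplus\beta$ at $\beta=0$ is lower triangular and unipotent over $\Fp[[\alpha]]$.
\end{lemma}
\begin{proof}
Call the factor $\cG_0$. Its Frobenius kernel is local with local dual, so it has a filtration $N_0\supset\dots\supset N_{d_0}=0$ with quotients $\alpha_p$. Choose an invariant derivation $D_j\in\operatorname{Lie}N_{j-1}$ lifting the standard generator of $\operatorname{Lie}\alpha_p$. The $\alpha_p$-torsor $\cG_0/N_j\to\cG_0/N_{j-1}$ becomes trivial after pushing out to $\mathbb G_a$. Hence there is a function $x_j$ on $\cG_0/N_j$ with $x_j(0)=0$ and $D_jx_j=1$. Since $D_ix_j=0$ for $i>j$, the matrix $J=(D_ix_j)_{j,i}$ is lower triangular and unipotent. So the $x_j$ are coordinates, and the Jacobian in question is $J(\alpha)J(0)^{-1}$.
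\end{proof}

Fix such coordinates, let $\lambda_j$ be the slope of the $j$-th coordinate, and group the coordinates into \emph{blocks} according to slope. Since $A$ is perfect, we obtain an isomorphism
\[
\iota:K(T):=\bigl((A^{\circ\circ})^d,\oplus\bigr)\xrightarrow{\ \sim\ }\ker L\subseteq V(T).
\]
For $m$ sufficiently divisible, $\pi:=p^m$ acts on $K$ by
\[
\pi k=(k_1^{q_1},\dots,k_d^{q_d}),\qquad q=p^m,\quad q_j=q^{1/\lambda_j}.
\]
Each $q_j$ is a power of $p$, and $q_j\geq q$ with equality exactly when $\lambda_j=1$. For $s>0$ let $K[s]=\{k:v(k)\ge s\}$. This is a group under both $+$ and $\oplus$, with the same cosets.

\begin{lemma}\label{lem.norms}
Let $s>0$. Then $\|\iota k\|$ is bounded on $K[s]$, and there is a $\delta>0$ such that $\|\iota k\|\le\delta$ implies $k\in K[s]$. Both bounds are independent of $T$.
\end{lemma}
\begin{proof}
Any sequence $k_i\in K[s](T_i)$ defines an element of $K[s]$ on the amalgam, and this gives the first claim. Suppose that $\|\iota k_i\|\to0$ and $v(k_i)<s$. Dividing the $k_i$ by slowly growing powers of $\pi$, we may assume also that $v(k_i)\to0$. On the amalgam, $\sum\iota k_i$ converges to some $\iota k$. Then $0<v(k)\le v(k_i)$ for all $i$, a contradiction.
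\end{proof}

We rescale $\iota$ by a power of $p$ so that $\|\iota k\|<1$ on $K[1/2]$. All of these constants can be computed over $\Fbar((\varpi^{1/p^\infty}))$, so they do not depend on $S$.

\subsection{Regular series}
Let $B$ be the ring of a test object. A function on $K[s]$ over $B$ is a convergent series $F=\sum F_Jh^J$, with $J\in\mathbb Z[1/p]_{\ge0}^d$ and $F_J\in B$, and $v(F)=\min(v(F_J)+s|J|)$. We call $F$ \emph{regular} if all of its exponents are integers.

\begin{lemma}\label{lem.inv}
Let $e_1,\dots,e_d$ be regular functions on the polydisc $\{v(h_j)\ge s_j\}$ with $v(e_j)>s_j$. Then $h\mapsto h+e(h)$ is an automorphism of the polydisc with a regular inverse, and it preserves $\min_j(v(h_j-h_j')-s_j)$. If the $e_j$ depend regularly on further variables, so does the inverse.
\end{lemma}
\begin{proof}
Since the exponents are integers, $e$ is a strict contraction for this distance. The inverse is the limit of the usual fixed point iteration.
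\end{proof}

Let $y\in B^d$ satisfy $v(y)\ge-1$, and let $t\in p^{\mathbb Z}$. For a function $F$ on $K[1]$, define
\begin{equation}\label{eq.Pi}
(\Pi_tF)(h)=\sum_{J\in[0,t)^d}(-y-h)^J\cdot[k^J]\,F(h+k),
\end{equation}
where $[k^J]$ extracts the coefficient of $k^J$. This is the standard splitting of Frobenius attached to the coordinates $y+h$.

\begin{lemma}\label{lem.Pi}
The operator $\Pi_t$ is a $B$-linear projection onto the series whose exponents lie in $t\mathbb Z^d$, and $v(\Pi_tF)\ge v(F)-2dt$.
\end{lemma}
\begin{proof}
The $J$-th term of \eqref{eq.Pi} is $O(v(F)-2|J|)$, which gives the estimate. The functions $F=(y+h)^Ih^{tN}$, with $I\in[0,t)^d$ and $N\in\mathbb Z_{\geq0}^d$, span a dense submodule. For such an $F$, the part of $F(h+k)$ with $k$-exponents in $[0,t)^d$ is $(y+h+k)^Ih^{tN}$. Substituting $k=-y-h$ gives $F$ if $I=0$, and $0$ otherwise.
\end{proof}

\section{A Lipschitz implicit function theorem}\label{s.lip}

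We keep the notation of \S\ref{s.prelim}. The goal of this section is the following.

\begin{theorem}\label{thm.lip}
There is an $\epsilon>0$, independent of $S$, with the following property. Let $g$ be a natural transformation from $\{u\in V:\|u\|<1\}$ to $W$ such that
\[
\|g(0)\|\le\epsilon\qquad\text{and}\qquad\|g(u)-g(u')\|\le\epsilon\|u-u'\|
\]
on every test object. Then $\cN=\{u\in V:\|u\|<1,\ L(u)=g(u)\}$ has an open subfunctor that is isomorphic to $\bB^d_S$ and contains every point of $\cN$ with $\|u\|\le\epsilon$.
\end{theorem}

\subsection{An example}
The difficulty is already visible on the perfectoid disc. For small $\gamma\ne0$, the map $\sigma(y)=y+\gamma y^{1/p}$ is uniformly close to the identity, but it has $p$ zeros. However, the offending term can be recovered from the increment $c(h)=\sigma(y+h)-\sigma(y)=h+\gamma h^{1/p}$. Indeed, $(\Pi_1c)(0)=-\gamma y^{1/p}$, and adding this to $\sigma$ gives the identity. Although $\cN$ comes with no coordinates, it has well-defined increments up to a small error, so the same correction can be made there.

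\subsection{Increments}
We choose constants in the following order. Let $t$ be a power of $p$ with $t\le1/(100d^2)$, and let $a=2d+10$. Choose $m$ so that
\[
q\ge100\qquad\text{and}\qquad t(q/2-2d-2)\ge a+1.
\]
Put $Q=\max q_j$, $a'=(a+4d+1)Q$ and $a''=a'+2d$. Finally, choose $\delta\le|\pi|$ such that $\|\iota k\|\le\delta$ implies $k\in K[a'']$, and put $\epsilon=\delta/\kappa$.

The functors $\cN$ and $K[s]$ depend only on the ring $A$. A morphism from a product of polydiscs $K[s]$ to $\cN$ is therefore the same as a point of $\cN$ over the ring of functions on that product. We apply the constructions below to these universal points.

\begin{lemma}\label{lem.newton}
If $u\in V(T)$ satisfies $\|u\|<1$ and $\|Lu-g(u)\|\le\gamma\le\epsilon$, then there is a $u'\in\cN(T)$ with $\|u'-u\|\le\kappa\gamma$.
\end{lemma}
\begin{proof}
Subtract from $u$ a preimage of $Lu-g(u)$ of norm at most $\kappa\gamma$. The new error is at most $\epsilon\kappa\gamma=\delta\gamma$. Now iterate.
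\end{proof}

Suppose that $u,u'\in\cN(T)$ and $\|u'-u\|\le|\pi|^n$, where $n\geq0$. Then $\|L(u'-u)\|\le\epsilon|\pi|^n$, so there is a $k\in K(T)$ with
\[
\|\pi^{-n}(u'-u)-\iota k\|\le\delta.
\]
We write $\partial_n(u,u')$ for the class of $k$ modulo $K[a'']$. It is well defined and compatible with pullback. Any assertion about $\partial_n(u,u')$ includes the assertion that it is defined. We have:
\begin{enumerate}
\item[(D1)] $\partial_n(u,u'')=\partial_n(u,u')\oplus\partial_n(u',u'')$.
\item[(D2)] For $u\in\cN(T)$ and $k\in K[1/2](T)$, there is a $u'$ with $\partial_n(u,u')=k$.
\item[(D3)] If $\partial_{n+1}(u,u')$ is defined, then $\partial_n(u,u')=\pi\partial_{n+1}(u,u')$. It is defined whenever $\partial_n(u,u')\in\pi K[1/2]$.
\end{enumerate}
For (D2), apply Lemma \ref{lem.newton} to $u+\pi^n\iota k$. The other two are immediate.

\subsection{Frames}
Let $D$ be a copy of $K[1]$ over $S$, and let $B$ be its ring of functions. This is the ball that will parametrize $\cN$.

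\begin{definition}
A \emph{frame of level $n$ and precision $s\le a''$} is a tuple $(y,*,\sigma,c)$ as follows.
\begin{enumerate}
\item[(F1)] $y\in B^d$ satisfies $v(y)\ge-1$, and $*$ is an action of $(K[1],+)$ on $D$ with $y(z*h)=y(z)+h$.
\item[(F2)] $c(z,h)$ is a $d$-tuple of functions on $D\times K[1]$, regular in $h$, with $c(z,0)=0$. Moreover $c=\omega h+O(3/2)$ for some block diagonal $\omega\in\GL_d(B)$ with $v(\omega^{\pm1})\ge-1/10$.
\item[(F3)] $\sigma:D\to\cN$ is a morphism with $\partial_n(\sigma(z),\sigma(z*h))\equiv c(z,h)\pmod{K[s]}$.
\end{enumerate}
\end{definition}

In the presence of a frame, the operators $\Pi$ are formed using $y(z)$. By (D1),
\begin{equation}\label{eq.cocycle}
c(z*h,k)=\bigl(c(z,h+k)\ominus c(z,h)\bigr)+O(s).
\end{equation}
Since $\omega^{-1}c=h+O(7/5)$, Lemma \ref{lem.inv} shows that $c(z,\cdot)$ is injective and has a regular inverse $H(z,\beta)=\sum H_I\beta^I$ on $K[11/10]$. It satisfies
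\begin{equation}\label{eq.H}
v(H(z,\beta))\ge v(\beta)-\tfrac1{10},\qquad v(H_I)\ge-\tfrac{11}{10}|I|,\qquad H=\omega^{-1}\beta+O(\tfrac75).
\end{equation}
The linear part of $H$ is thus $\omega^{-1}+O(3/10)$. So each of its diagonal blocks is invertible, and both the block and its inverse are $O(-1/10)$.

The first proposition improves the precision of a frame. The second raises the level at the cost of precision.

\begin{proposition}\label{prop.smooth}
Given a frame $(y,*,\sigma,c)$ of level $n$ and precision $a$, there is a frame $(y,*,\sigma',c')$ of level $n$ and precision $a'$ with $\partial_n(\sigma,\sigma')\in K[10]$.
\end{proposition}
\begin{proof}
Choose a representative $\tilde c(z,h)$ of $\partial_n(\sigma(z),\sigma(z*h))$ over $D\times K[1]$. Then $\tilde c=c+O(a)$, and $\tilde c$ satisfies \eqref{eq.cocycle} with error $O(a'')$. For a parameter $\beta\in K[1/2]$, let $\Psi(z,h,\beta)$ be the result of applying $\Pi_1$ to the function $h\mapsto\beta\ominus\tilde c(z,h)$. It is regular in $(h,\beta)$. Since $\Pi_1$ fixes the regular function $\beta\ominus c$, we have $\Psi=(\beta\ominus c)+O(10)$.

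Apply Lemma \ref{lem.inv} to $\beta\mapsto\Psi\oplus c=\beta+O(10)$. We find that $\Psi(z,h,\cdot)$ has a unique zero $c^*(z,h)$, that $c^*$ is regular in $h$, that $c^*=c+O(10)$, and that
\begin{equation}\label{eq.iso}
v(\Psi(z,h,\beta))=v(\beta-c^*(z,h)).
\end{equation}
Put $e(z)=c^*(z,0)\in K[10]$, and use (D2) to choose $\sigma'$ with $\partial_n(\sigma,\sigma')=e$.

By \eqref{eq.Pi}, (F1) and the cocycle relation for $\tilde c$,
\[
\Psi(z*h,0,\beta)=\Psi\bigl(z,h,\beta\oplus\tilde c(z,h)\bigr)+O(a''-2d).
\]
The left side vanishes for $\beta=e(z*h)$. So \eqref{eq.iso} gives $e(z*h)\oplus\tilde c(z,h)=c^*(z,h)+O(a')$. By (D1),
\[
\partial_n(\sigma'(z),\sigma'(z*h))\equiv c^*(z,h)\ominus e(z)=:c'(z,h)\pmod{K[a']}.
\]
The function $c'$ is regular in $h$, vanishes at $h=0$, and equals $c+O(10)$. Hence it satisfies (F2) with the same $\omega$.
\end{proof}

\begin{proposition}\label{prop.refine}
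Given a frame $(y,*,\sigma,c)$ of level $n$ and precision $a'$, there is a frame $(y',*',\sigma,c')$ of level $n+1$ and precision $a$ such that:
\begin{enumerate}
\item[(i)] if $c(z,h)\in\pi K[2]$, then $z*h=z*'h'$ for some $h'\in K[1]$;
\item[(ii)] for $h'\in K[1]$, we have $z*'h'=z*h$ for some $h$ with $v(h)\ge2v(h')$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the new coordinates.} If $\lambda_j=1$, put $f_j=y_j$. If $\lambda_j<1$, put $t_j=tq_j$, which is a positive integer. Let $\Phi_j(z,h,\beta)$ be the result of applying $\Pi_{t_j}$ to $h\mapsto(\beta\ominus c(z,h))_j$. This is an ordinary power series in the coordinates of $\beta$ that belong to the block of $j$. Its coefficients are $O(-2dt_j)$, and their exponents in $h$ lie in $t_j\mathbb Z^d$. By \eqref{eq.Pi} and \eqref{eq.cocycle},
\[
\Phi_j(z*h,0,0)=\Phi_j(z,h,c(z,h))+O(a'-2dt_j).
\]
Apply $\Pi_1$ to the left side, and let $f_j(z)$ be the value of the result at $h=0$. By (F1), its value at a general $h$ is $f_j(z*h)$. The main term on the right is regular in $h$, so it is fixed by $\Pi_1$. Therefore
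\begin{equation}\label{eq.f}
f_j(z*h)=\Phi_j(z,h,c(z,h))+O(a'-2dt_j-2d).
\end{equation}
For every $j$, the function $f_j(z*h)$ is regular in $h$. Put $y_j'=f_j^{1/q_j}$. When $\lambda_j<1$ we have $v(y_j')\ge-2dt-2d/q$, and $q>4d$. So $v(y')\ge-1$.

\emph{Step 2: their variation.} For $\eta\in K[1/2]$, put
\[
\Theta(z,\eta)=y'\bigl(z*H(z,\pi\eta)\bigr)-y'(z),
\]
\[
R_j(z,\eta)=\begin{cases}\bigl(\Phi_j(z,0,\pi\eta)-\Phi_j(z,0,0)\bigr)^{1/q_j}&\text{if }\lambda_j<1,\\ H_j(z,\pi\eta)^{1/q}&\text{if }\lambda_j=1.\end{cases}
\]
We claim that
\begin{equation}\label{eq.TR}
\Theta=R+O(a+1).
\end{equation}
If $\lambda_j=1$, then $\Theta_j=R_j$. If $\lambda_j<1$, note that $h=H(z,\pi\eta)$ is $O(q/2-1)$. As the exponents of $\Phi_j$ in $h$ lie in $t_j\mathbb Z^d$,
\[
\Phi_j(z,h,\pi\eta)=\Phi_j(z,0,\pi\eta)+O\bigl(t_j(q/2-2-2d)\bigr).
\]
Combine this with \eqref{eq.f} and take $q_j$-th roots. Both errors become $O(a+1)$ by the choice of $q$ and $a'$, which proves the claim.

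The series $R=\sum R_I\eta^I$ is regular and has no constant term. It satisfies $v(R_I)\ge-|I|/50$, by the bound on $\Phi_j$ and by \eqref{eq.H}. Its linear part $U$ is block diagonal. On a block of slope less than $1$, the matrix $U$ is unipotent and triangular, by Lemma \ref{lem.unip} and because $\Pi_{t_j}$ fixes constants. Its entries are $O(-2dt)$, so its inverse is $O(-2d^2t)$. On the block of slope $1$, it is the entrywise $q$-th root of the corresponding block of the linear part of $H$. Thus $v(U^{\pm1})\ge-1/50$, and
\begin{equation}\label{eq.R}
U^{-1}R(z,\eta)=\eta+O(2s-\tfrac3{50})\qquad\text{for }\eta\in K[s],\ s\ge\tfrac12.
\end{equation}

\emph{Step 3: the new action.} By \eqref{eq.TR} and \eqref{eq.R}, $U^{-1}\Theta=\eta+O(9/10)$ on $K[1/2]$. The series $\Theta$ need not be regular in $\eta$. However, in terms of $\beta=\pi\eta$,
\[
\pi\bigl(U^{-1}\Theta\bigr)=(\pi U^{-1}\pi^{-1})\bigl(f(z*H(z,\beta))-f(z)\bigr).
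\]
This is regular in $\beta$, since $U$ is block diagonal and so $\pi U^{-1}\pi^{-1}$ is linear. Its $j$-th coordinate is $\beta_j+O(9q_j/10)$ on the polydisc $\{v(\beta_j)\ge q_j/2\}$. By Lemma \ref{lem.inv}, it is an automorphism of that polydisc. Hence $U^{-1}\Theta$ is an automorphism of $K[1/2]$. For $h'\in K[1]$, let $\eta(z,h')\in K[1/2]$ be the unique solution of $\Theta(z,\eta)=h'$, and put
\[
z*'h'=z*H\bigl(z,\pi\eta(z,h')\bigr).
\]

Declare $z$ equivalent to $z*h$ when $c(z,h)\in\pi K[1/2]$. This is an equivalence relation by \eqref{eq.cocycle}, since $K[a']\subseteq\pi K[1/2]$. We have just shown that $y'$ is injective on each class, and $z*'h'$ is the unique point in the class of $z$ where $y'$ equals $y'(z)+h'$. So $*'$ is an action and (F1) holds.

If $\eta\in K[2]$, then $\Theta(z,\eta)\in K[1]$, which gives (i). For (ii), let $s=v(h')\geq1$, so that $U^{-1}h'=O(s-1/50)$. The automorphism above fixes $0$ and preserves $\min_j(v(\beta_j)-q_j/2)$. Therefore $v(\pi\eta(z,h'))\ge q(s-1/50)$, and $v(H(z,\pi\eta))\ge2s$ by \eqref{eq.H}.

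\emph{Step 4: the new increment.} By \eqref{eq.R} and Lemma \ref{lem.inv}, $U^{-1}R$ is an isometric automorphism of $K[1/2]$ with a regular inverse. Let $c'(z,h')$ be the solution of $R(z,c')=h'$. It is regular in $h'\in K[1]$, vanishes at $0$, and is $O(49/50)$. By \eqref{eq.R}, $c'=U^{-1}h'+O(19/10)$, which gives (F2). By \eqref{eq.TR}, $\eta(z,h')=c'(z,h')+O(a)$. Finally,
\[
\partial_n(\sigma(z),\sigma(z*'h'))\equiv\pi\eta(z,h')\pmod{K[a']}.
\]
By (D3), $\partial_{n+1}(\sigma(z),\sigma(z*'h'))\equiv\eta(z,h')$ modulo $K[a'/Q]\subseteq K[a]$. This gives (F3).
\end{proof}

\subsection{Proof of Theorem \ref{thm.lip}}
By Lemma \ref{lem.newton}, there is a $\sigma_0:D\to\cN$ with $\|\sigma_0(z)-\iota z\|\le\delta$. Put
\[
y_0(z)=z,\qquad z*_0h=z+h,\qquad c_0(z,h)=(z+h)\ominus z=h+O(2).
\]
This is a frame of level $0$ and precision $a'$. Alternating Propositions \ref{prop.refine} and \ref{prop.smooth}, we obtain frames $(y_n,*_n,\sigma_n,c_n)$ of level $n$ and precision $a'$ with $\partial_{n+1}(\sigma_n,\sigma_{n+1})\in K[10]$. The $\sigma_n$ converge in $V(D)$ to a morphism $\sigma:D\to\cN$. By (D1) and (D3), and by Proposition \ref{prop.refine}(ii),
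\begin{equation}\label{eq.limit}
\partial_{n+1}(\sigma_n,\sigma)\in K[10]\qquad\text{and}\qquad z*_nh=z+O(2^n).
\end{equation}

\emph{The map $\sigma$ is injective.} Suppose $\sigma(z)=\sigma(z')$. We show by induction that, for every $n$, there is an $h\in K[1]$ with $z'=z*_nh$. This is clear for $n=0$. Given such an $h$ for $n$, the first part of \eqref{eq.limit} gives $\partial_{n+1}(\sigma_n(z),\sigma_n(z'))\in K[10]$. By (D3) and (F3), $c_n(z,h)\in\pi K[10]$, since $a'\ge10Q$. Proposition \ref{prop.refine}(i) then completes the induction. The second part of \eqref{eq.limit} now gives $z'=z$.

\emph{The image of $\sigma$.} For $u\in\cN(T)$, put $\rho(u)=\partial_0(\sigma_0(0),u)$. We show that $u\in\sigma(D(T))$ whenever $\rho(u)\in K[2]$. Start with $z_0=0$, and suppose that $z_n\in D(T)$ satisfies $\partial_n(\sigma_n(z_n),u)\in K[2]$. Solve $c_n(z_n,h)=k$ for a representative $k$ of this class, and put $z_{n+1}=z_n*_nh$. Then
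\[
\partial_n(\sigma_n(z_{n+1}),u)\in K[a']\subseteq\pi K[10].
\]
By (D3) and (D1), $\partial_{n+1}(\sigma_{n+1}(z_{n+1}),u)\in K[10]$, so the construction continues. By \eqref{eq.limit}, the $z_n$ converge to some $z\in D(T)$, and $\|\sigma(z_n)-u\|\le|\pi|^n$. The map $\sigma:D(T)\to V(T)$ is continuous, since its entries are uniform limits of finite sums of terms $p^i[f]$ with $f\in B$. Hence $\sigma(z)=u$.

\emph{Conclusion.} The inequalities $|\rho(u)_j|\le|\varpi|^2$ define a rational subset of $T$ that does not depend on the representative of $\rho(u)$. They therefore define an open subfunctor $\cN'\subseteq\cN$, which is contained in the image of $\sigma$. If $\|u\|\le\epsilon$, then $\rho(u)=0$, so $u$ lies in $\cN'$. Since $\rho(\sigma(z))\equiv z\pmod{K[10]}$, the preimage of $\cN'$ under $\sigma$ is $\{|z_j|\le|\varpi|^2\}\cong\bB^d_S$. Thus $\sigma$ restricts to an isomorphism $\bB^d_S\cong\cN'$.\qed

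\section{Proof of the main results}\label{s.main}

Smoothness over $X_S$ is meant in the sense of \cite[\S IV.4.1]{FS}. That is, $Z$ is sous-perfectoid and locally \'etale over an ordinary relative polydisc. Our statements are local on $S$, so we assume that $S$ is affinoid.

\subsection{Charts}

\begin{proposition}\label{prop.chart}
Let $Z\to X_S$ be smooth and separated. Let $T_\infty=\varprojlim T_i$ be a cofiltered limit of test objects, and suppose that $T_\infty=\Spa(C',C'^+)$ with $C'$ an algebraically closed field. Let $x\in\cM_Z(T_\infty)$ be such that $\cT_x$ has degree $d$ and slopes in $(0,1]$. Then, for some $i$, the point $x$ lies in an open subfunctor of $\cM_Z\times_ST_i$ that is isomorphic to $\bB^d_{T_i}$.
\end{proposition}
\begin{proof}
By the classification of vector bundles, we may fix an isomorphism $\cT_x\cong\cE_0$ with $\cE_0$ as in \S\ref{ss.bc}. (In rank $0$, Steps 1 and 2 below already give the result.) Write $Y_i=Y_{T_i,[1,p]}$, including for $i=\infty$. Then $Y_\infty=\varprojlim Y_i$ as diamonds, and the functions coming from the $Y_i$ are dense. The same holds for rational subsets and for polydisc bundles over them. Inclusions of quasi-compact opens and strict inequalities of norms that hold in the limit hold for large $i$. Sections of qcqs \'etale maps also descend to large $i$, by \cite[Proposition 11.23 and Lemma 15.6]{ECD}.

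Let $\bD$ be the ordinary closed polydisc of dimension $r$ and radius $\max(1,\|b_0\|)$. By a \emph{chart} over $U$ we mean an open immersion $\bD_U\to Z\times_{X_S}U$ over $U$.

\emph{Step 1: local charts over $T_\infty$.} Choose a finite rational cover $(U^\alpha)$ of $Y_\infty$ such that $x(U^\alpha)$ lies in a qcqs open subset of $Z$ with \'etale coordinates $\zeta^\alpha$. This cover descends to some $Y_{i_0}$. Let $M^\alpha$ be the matrix of $d\zeta^\alpha$ along $x$ in the given trivialization of $\cT_x$. The graph of $\zeta^\alpha(x)$ is the limit of its tubular neighborhoods. So for large $N$, the map
\[
w\longmapsto\zeta^\alpha(x)+p^NM^\alpha w
\]
lifts to a chart $j^\alpha$ over $U^\alpha$ centered at $x$. The transition maps between these charts are tangent to the identity, and the transition maps given by Frobenius are tangent to $b_0$. Increasing $N$ rescales these maps. Given $\gamma>0$, we may therefore assume that the former are within $\gamma$ of the identity on $\bD$, and that the latter are within $\gamma$ of $b_0$ on the unit polydisc.

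\emph{Step 2: descent.} A small change in $\zeta^\alpha(x)$ and $M^\alpha$ does not change the polydisc bundle $\zeta^\alpha(x)+p^NM^\alpha\bD$. So this bundle descends to some $T_i$, and so does its lift to $Z$. We obtain charts $j^\alpha_i$ over $T_i$ whose base changes are within $\gamma$ of the $j^\alpha$. For large $i$, their transition maps have the form $\mathrm{id}+e^{\alpha\beta}$ with $\|e^{\alpha\beta}\|\le2\gamma$.

\emph{Step 3: gluing.} The $e^{\alpha\beta}$ satisfy the additive cocycle condition up to an error of norm at most $(2\gamma)^2$. The augmented \v Cech complex of $\cO$ for our cover is exact over every test object over $T_{i_0}$. By Lemma \ref{lem.unif}, its boundaries have preimages bounded by a constant that is independent of $i$ and $\gamma$. We apply this to each coefficient of the power series. It allows us to reparametrize the charts by maps within a constant times $\gamma$ of the identity, so that the new transition maps are within a constant times $\gamma^2$ of the identity. For small $\gamma$, iterating this converges. The limiting charts agree on overlaps and give a single chart $j$ over $Y_i$. Its base change to $U^\alpha$ is within a constant times $\gamma$ of $j^\alpha$.

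\emph{Step 4: the equation.} Let $\epsilon$ be as in Theorem \ref{thm.lip}. Take $\gamma$ small and then $i$ large. Then $x=j(u_x)$ with $\|u_x\|\le\epsilon$. Moreover, the Frobenius transition map of $j$ is an ordinary power series $\Phi$ over $Y_{T_i,[1,1]}$ with $\|\Phi-b_0\|\le\epsilon$ on the unit polydisc. For a test object $T/T_i$ and $u\in V(T)$ with $\|u\|<1$, the section $j(u)$ descends to $X_T$ exactly when $u=\Phi(\varphi u)$. This is the equation $L(u)=g(u)$ for $g(u)=(\Phi-b_0)(\varphi u)$, and $g$ satisfies the hypotheses of Theorem \ref{thm.lip}.

The resulting functor $\cN$ consists of those sections that map $Y_{T,[1,p]}$ into the open unit polydisc of the chart. That polydisc is partially proper and $Z$ is separated, so its image is stable under specialization. Hence, for any section over $X_T$, the points of $Y_{T,[1,p]}$ mapping outside it come from a compact subset of the Berkovich spectrum. The image of this subset in the Berkovich spectrum of $T$ is closed. So $\cN$ is open in $\cM_Z\times_ST_i$, and Theorem \ref{thm.lip} finishes the proof.
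\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.A}]
Apply Proposition \ref{prop.chart}, taking the $T_i$ to be the affinoid \'etale neighborhoods of $\bar s$. When $S=\Spa\,C^\flat$, take the constant system. The ball $\{|z_j|\le|\varpi|^2\}$ is an open neighborhood of $0$ in $K\cong\BC(\cT_x)$.
\end{proof}

\subsection{Intersections}
We use the analytic version of dilatation \cite[\S3.2]{BLR}. Let $\Delta\subseteq X_S$ be the divisor attached to an untilt of $S$. A \emph{submanifold} $M\subseteq Z_\Delta$ is a closed subspace of an open subset $\Omega\subseteq Z_\Delta$ that is locally the zero locus of part of a system of \'etale coordinates.

\begin{lemma}\label{lem.dil}
There is a smooth separated $Z^M\to X_S$ whose sections are the sections $x$ of $Z$ with $x(\Delta)\subseteq M$. Its tangent bundle along $x$ is the subsheaf of $\cT_x$ consisting of the vectors that are tangent to $M$ over $\Delta$.
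\end{lemma}
\begin{proof}
Remove $Z_\Delta\setminus\Omega$ from $Z$. Near a point of $Z_\Delta$, let $\xi$ be an equation for $\Delta$. Away from $M$, we remove $Z_\Delta$. Near a point of $M$, lift the given coordinates to functions $\zeta_1,\dots,\zeta_r$ on an open subset of $Z$, so that $M=\{\xi=\zeta_1=\dots=\zeta_l=0\}$. After shrinking, these are \'etale coordinates, because their Jacobian is invertible \cite[\S IV.4.1]{FS}. Pull back this \'etale map along
\[
\bA^r\to\bA^r,\qquad w\mapsto(\xi w_1,\dots,\xi w_l,w_{l+1},\dots,w_r).
\]
The result is smooth over $X_S$ and separated over $Z$. Consider a map to our open subset of $Z$ from $X_T$, or from a smooth space over $X_S$, defined locally on the source. It lifts to the pullback if and only if it takes the divisor $\xi=0$ into $M$, and the lift is unique. So the local pieces glue, and they have the stated sections. The tangent bundle is read off from the coordinates $w$.
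\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.B}]
Let $Z$ be the total space of $\cE$ and let $\Delta=\infty$. The intersection is $\cM_{Z^M}$. Its tangent bundle at $x$ is $\cE_W\subseteq\cE$, which has slopes at most $1$ and degree $\deg\cE-\operatorname{codim}M$. Apply Theorem \ref{thm.A}.
\end{proof}

\subsection{The Jacobian criterion}

\begin{proof}[Proof of Theorem \ref{thm.C}]
We first reduce to slopes at most $1$. On the curve over $S$ for the field $\mathbb Q_{p^2}$, the element $\varpi$ determines an untilt and a section of $\cO(1)$ that cuts out the associated divisor \cite[Propositions II.2.2 and II.2.3]{FS}. Push forward the resulting map $\cO(1)\to\cO(2)$ to $X_S$. This gives an exact sequence
\[
0\to\cO(1/2)\to\cO(1)^2\to\cO_\Delta\to0.
\]
Choose an open subset $\Omega\subseteq Z_\Delta$ containing $x(\Delta)$, with \'etale coordinates $\zeta:\Omega\to\bA^r_\Delta$. Let $\cF=\cO(1)^{2r}$, and write $f\mapsto\bar f$ for the surjection $\cF\to\cO_\Delta^r$. Apply Lemma \ref{lem.dil} to the product of $Z$ with the total space of $\cF$, and to the submanifold $\{(z,f):z\in\Omega,\ \zeta(z)=\bar f\}$. Call the result $\widetilde Z$.

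Then $\cM_{\widetilde Z}$ is a torsor under $\BC(\cO(1/2)^r)$ over the open subfunctor of $\cM_Z$ where $\Delta$ maps into $\Omega$. This torsor is trivial over affinoids, since $H^1(X_T,\cO(1/2))=0$, and the group is an open perfectoid ball of dimension $r$. So $\cM_{\widetilde Z}\to\cM_Z$ is a ball submersion of dimension $r$, and $x$ lifts to a point $\tilde x$. There are exact sequences
\[
0\to\cO(1/2)^r\to\cT_{\tilde x}\to\cT_x\to0,\qquad 0\to\cT_x(-\Delta)\to\cT_{\tilde x}\to\cF\to0.
\]
By the first, $\cT_{\tilde x}$ has positive slopes and degree $d+r$. By the second, its largest slope is at most $\max(1,\lambda-1)$, where $\lambda$ is the largest slope of $\cT_x$. Ball submersions are stable under composition. After finitely many repetitions, we may therefore assume that $\cT_x$ has slopes in $(0,1]$.

Let $T_\infty=\Spa(C',C'^+)$ be the source of $x$. Each finite subset of $C'^+$ defines a map from $T_\infty$ to some $\bB^e_S$. Then $T_\infty$ is the cofiltered limit of the rational subsets $T_i$ of these balls through which it factors. Proposition \ref{prop.chart} gives an open subfunctor $P\subseteq\cM_Z\times_ST_i$ that contains $x$ and is isomorphic to $\bB^d_{T_i}$. The maps $P\to\cM_Z$ and $P\to S$ are ball submersions of dimensions $e$ and $d+e$.

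The maps we have constructed are composites of open immersions and of separated maps that are locally projections from perfectoid balls. So they are separated and cohomologically smooth \cite[Theorem 24.1]{ECD}, and $P$ surjects onto an open neighborhood of $x$. The last assertion now follows from \cite[Proposition 23.13]{ECD}. That result says that a compactifiable map $f$, representable in locally spatial diamonds, is cohomologically smooth if $g$ and $f\circ g$ are so for some separated surjection $g$.
\end{proof}

\section{Moduli of local shtukas}\label{s.sht}

Weil restriction changes neither $\sM^\tau$ nor its very special locus, so we assume that $E=\Qp$. The $T$-points of $\sM^\tau$ are the isomorphisms of $G$-bundles $\cE_1\to\cE_b$ over $X_T\setminus\infty$ that are meromorphic of type $[\mu]$ along $\infty$ and induce $\tau$ under $\det:G\to G/G^\der$. This is a partially proper locally spatial diamond; see \cite[Lecture 23]{SW20}. We realize it as a space of sections, extending the construction of \cite{IW} for EL data.

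\subsection{A smooth model}
Choose a finite extension $F\subseteq C$ of $\Qp$ that splits $G$, and a split maximal torus $T_0\subseteq G_F$ through which a dominant $\mu\in[\mu]$ factors. Let $\Gamma=G_F^\der\times G_F^\der$ act on $G_F$ by $g\mapsto g_1gg_2^{-1}$. Over $\bA^1=\Spec\,F[\xi]$, let $\mathcal H\subseteq\Gamma\times\bA^1$ be the closure of the stabilizer of $\mu(\xi)$ over $\xi\ne0$. It is a flat closed subgroup scheme, and it is smooth because its fibers have characteristic zero. The quotient
\[
Z_\mu=(\Gamma\times\bA^1)/\mathcal H
\]
is a smooth separated algebraic space over $\bA^1$. It equals $G^\der\mu(\xi)$ over $\xi\neq0$. The proof of the next lemma follows the construction of Vinberg's monoid \cite{Vin}.

\begin{lemma}\label{lem.qaff}
The space $Z_\mu$ is a quasi-affine scheme.
\end{lemma}
\begin{proof}
Choose finitely many irreducible representations $V_i$ whose highest weights generate $X^*(T_0)$, and let $m_i$ be the least weight of $\mu$ on $V_i$. The tuple $(\xi^{-m_i}\mu(\xi)|_{V_i})_i$ extends over $\xi=0$, where it consists of the projections onto the weight spaces $V_i^{m_i}$. Its orbit map gives a morphism $Z_\mu\to\prod_i\operatorname{End}(V_i)\times\bA^1$, which is injective over $\xi\ne0$.

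Suppose that $(g_1,g_2)$ fixes the projections. Then $g_1$ preserves their images and $g_2$ preserves their kernels. So $g_1\in P^-$ and $g_2\in P^+$, where $P^\pm$ are the opposite parabolic subgroups defined by $\mu$. The Levi components of $g_1$ and $g_2$ agree on $\bigoplus V_i^{m_i}$. This representation of the Levi subgroup is faithful, as its weights generate $X^*(T_0)$. So the Levi components are equal, and the stabilizer has dimension at most $\dim G^\der$, which is the dimension of the fibers of $\mathcal H$. Our morphism is therefore quasi-finite and separated, and the lemma follows from Zariski's main theorem.
\end{proof}

Let $U$ be a small rational neighborhood of $\infty$ in an annulus. We may assume that $F\subseteq\cO(U)$ compatibly with $F\subseteq C$, that $\infty$ has an equation $\xi\in\cO(U)$, and that $\cE_1$ and $\cE_b$ are trivialized on $U$. The surjection of split tori $T_0\to G_F/G_F^\der$ has connected kernel, so it has a section. We can therefore adjust the trivializations so that $\tau=\det\mu(\xi)$.

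Over $X\setminus\infty$, let $Z$ be the $G^\der$-torsor of isomorphisms $\cE_1\to\cE_b$ of determinant $\tau$. Over $U$, let $Z$ be the analytification of the pullback of $Z_\mu$. These agree over $U\setminus\infty$, so they define a smooth separated $Z\to X$.

\begin{proposition}\label{prop.sht}
We have $\cM_Z=\sM^\tau$. At a geometric point $x$, the bundle $\cT_x$ is the sum of $\mathfrak g^\der\otimes\cO$ and $\cE_b(\mathfrak g^\der)$, where the two are identified away from $\infty$ by $x$.
\end{proposition}
\begin{proof}
Let $T$ be affinoid, and let $B_T$ be the ring of functions on the preimage of $U$ in $X_T$. By Lemma \ref{lem.qaff}, a section of $Z$ over this preimage is a $B_T$-point of $Z_\mu$. So a section of $Z$ over $X_T$ gives a meromorphic isomorphism of determinant $\tau$, and is determined by it. At each geometric point of $T$, the resulting $B_\dR^+$-point of $Z_\mu$ lifts to $\Gamma$ by Hensel's lemma. Hence the isomorphism has type $[\mu]$.

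Conversely, let $g\in\sM^\tau(T)$. By \cite[Proposition VI.2.4]{FS}, we can write $g=g_1\mu(\xi)g_2^{-1}$ v-locally on $T$, with $g_i\in G(B_\dR^+)$. Since $\det g_1=\det g_2$, we can multiply both by the same element of $T_0(B_\dR^+)$ and assume that $(g_1,g_2)\in\Gamma(B_\dR^+)$. Thus $g$ extends v-locally to a $B_\dR^+$-point of $Z_\mu$. Every function on $Z_\mu$ then takes a value at $g$ that lies in $B_T[1/\xi]\cap B_\dR^+(T)=B_T$. The resulting $B_T$-point of $\Spec\,\cO(Z_\mu)$ lies in the open subscheme $Z_\mu$, both along $\xi=0$ and away from it. So $g$ extends to a section of $Z$.

Finally, the derived groups of the automorphism groups of $\cE_1$ and $\cE_b$ act on $Z$, and together they act transitively on its fibers. This gives a surjection $(\mathfrak g^\der\otimes\cO)\oplus\cE_b(\mathfrak g^\der)\to\cT_x$. Away from $\infty$ it is an isomorphism on each summand, and the description of $\cT_x$ follows.
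\end{proof}

\subsection{Proof of Theorem \ref{thm.D}}
The bundle in Proposition \ref{prop.sht} is the bundle $\cE^\circ_{\max}$ of \cite{Howe}. By \cite[Proposition 2.3.5]{Howe}, its slopes are non-negative, and they are all positive exactly when $x$ is not very special. Part (1) now follows from Theorem \ref{thm.C}.

The bundle $\cT_x$ contains $\mathfrak g^\der\otimes\cO$ with colength $\langle2\rho,\mu\rangle$, so this number is its degree. If $\mu$ is minuscule, then $\cT_x\subseteq\mathfrak g^\der\otimes\cO(\infty)$, so its slopes are at most $1$. Part (2) follows from Theorem \ref{thm.A} by untilting.\qed

\begin{remark}
For minuscule $\mu$, the product of the two period maps is evaluation at $\infty$ followed by the smooth map $Z_\infty\to G/P^-\times G/P^+$. By Lemma \ref{lem.dil}, the preimage in $\sM^\tau$ of a smooth rigid subvariety of this product is again a space of sections, with slopes at most $1$. So the transverse intersections of \cite[\S6]{HK} are perfectoid balls near each $C$-point at which their tangent space is connected.
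\end{remark}

\begin{remark}\label{rem.cm}
Let $x$ be a CM point of the height two Lubin--Tate space $\sM^\tau$. Then $\cT_x$ has a summand $\cO$, so $\BC(\cT_x)$ has no non-empty connected open subset. On the other hand, the $C$-points that are not very special are dense, so every neighborhood of $x$ contains perfectoid discs by Theorem \ref{thm.D}. Thus no neighborhood of $x$ is isomorphic to an open subset of its tangent space, although the two agree locally on $C$-points by \cite[\S5]{HL}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{Howe} S.~Howe, \emph{A cohomological smoothness conjecture for moduli of mixed characteristic local shtukas with one leg}, arXiv:2508.11595.

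\bibitem{HK} S.~Howe and C.~Klevdal, \emph{Admissible pairs and $p$-adic Hodge structures III: Variation and unlikely intersection}, arXiv:2603.22610.

\bibitem{HL} S.~Howe and R.~Li, \emph{$\mathbb Q_p$-analytic intersections of $\mathbb C_p$-analytic manifolds with perfectoid Banach--Colmez spaces}, arXiv:2611.31104.

\bibitem{IW} A.~B.~Ivanov and J.~Weinstein, \emph{The smooth locus in infinite-level Rapoport--Zink spaces}, Compos. Math. \textbf{156} (2020), 1846--1872.

\bibitem{Karcher} H.~Karcher, \emph{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. \textbf{30} (1977), 509--541.

\bibitem{Reif} E.~R.~Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. \textbf{104} (1960), 1--92.

\bibitem{ECD} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem{SchMot} P.~Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.

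\bibitem{SW13} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013), 145--237.

\bibitem{SW20} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, Princeton University Press, 2020.

\bibitem{Vin} E.~B.~Vinberg, \emph{On reductive algebraic semigroups}, in Lie groups and Lie algebras: E.~B.~Dynkin's Seminar, Amer. Math. Soc. Transl. Ser. 2, 169 (1995), 145--182.

\bibitem{Wein} J.~Weinstein, \emph{Semistable models for modular curves of arbitrary level}, Invent. Math. \textbf{205} (2016), 459--526.

\end{thebibliography}

\end{document}
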